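\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{| #1 \rangle}

\title{Explicit channels with maximally non-additive output R\'enyi entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p>1$ we construct explicit quantum channels whose minimum output R\'enyi $p$-entropy is proportional to the number of input qubits, and increases by only $o(1)$ when the channel is tensored with itself. Violations of additivity of this strength were obtained at random by Hayden and Winter. The main ingredient is an explicit family of unitary matrices whose quotients carry every product vector to a highly entangled one, which we analyse using a sum-product estimate.
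\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi$ be a quantum channel, that is, a completely positive trace preserving map between matrix algebras. Let $1<p\le\infty$, and let $p'$ be the conjugate exponent. The maximal output $p$-norm and the minimum output R\'enyi entropy of $\Phi$ are
\[
\nu_p(\Phi)=\max_\rho \|\Phi(\rho)\|_p, \qquad H_p^{\min}(\Phi)=-p'\log \nu_p(\Phi),
\]
where $\rho$ runs over density matrices and $\|\cdot\|_p$ is the Schatten norm. Any two channels satisfy
\begin{equation}
\label{range}
H_p^{\min}(\Phi)\le H_p^{\min}(\Phi\otimes\Psi)\le H_p^{\min}(\Phi)+H_p^{\min}(\Psi).
\end{equation}
The upper bound comes from product inputs. The lower bound follows from the identity $\nu_p(\Phi\otimes\mathrm{id})=\nu_p(\Phi)$ of Amosov, Holevo and Werner \cite{AHW}, who conjectured that the upper bound is always attained. Hayden and Winter \cite{HW} showed that the opposite extreme occurs. For each $p>1$, a suitable random channel $\Phi$ has entropy proportional to the logarithm of its input dimension, while $H_p^{\min}(\Phi\otimes\overline{\Phi})=H_p^{\min}(\Phi)+O_p(1)$. Hastings \cite{Ha} then disproved additivity for the von Neumann entropy, also by a random construction.

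The problem of replacing these random channels by explicit ones has a long history. Explicit counterexamples were found for $p>4.79$ in \cite{WH}, for $p>2$ in \cite{GHP}, and for all $p>1$ by Derksen and Lovitz \cite{DL}. In each of them the violation is bounded; see \cite[Section 1.2]{DL} for a comparison with \cite{HW}. More recently, deterministic counterexamples for the von Neumann entropy have appeared in \cite{SG, ZZCW}, and explicit channels with arbitrarily large violations in \cite{SG, ZCW}. We know of no earlier explicit family that reaches the lower bound in (\ref{range}) with an entropy proportional to the number of input qubits. The following theorem provides one for every $p>1$.

\begin{theorem}
\label{channel}
Let $q>240$ be prime, and let $1\le J\le q$ be an integer. There is an explicit channel $\Phi=\Phi_{q,J}$, with input dimension at most $8q^{802}$ and output dimension $q^{481}$, such that
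\begin{equation}
\label{main}
\frac1J\le \nu_p(\Phi\otimes\Phi)\le\nu_p(\Phi)\le \frac1J+O\big(q^{-1/(40p')}\big)
\end{equation}
for all $1<p\le\infty$, with an absolute implied constant. In particular, if $p$ is fixed and $J=\lfloor q^{1/(50p')}\rfloor$, then as $q\to\infty$ we have both
\[
H_p^{\min}(\Phi)=\tfrac1{50}\log q+o(1)\qquad\text{and}\qquad H_p^{\min}(\Phi\otimes\Phi)=\tfrac1{50}\log q+o(1).
\]
\end{theorem}

The channel is given by the formulas (\ref{Wdef}), (\ref{real}) and (\ref{Phidef}) below, and its Kraus operators can be written down deterministically in time polynomial in the dimension. These formulas involve only finite field arithmetic, controlled phases, and the Fourier transform modulo $q$. Once the fields are fixed, $\Phi$ can therefore be implemented to accuracy $\epsilon$ by a quantum circuit of size polynomial in $\log(q/\epsilon)$, using \cite{Ki} for the Fourier transform. The error term in (\ref{main}) decreases with $p$, so the channel chosen for one exponent satisfies $H_p^{\min}(\Phi\otimes\Phi)=H_p^{\min}(\Phi)+o(1)$ for all larger exponents as well.

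We deduce Theorem \ref{channel} from an uncertainty principle for tensor factorisations. If $A$ and $E$ are Hilbert spaces and $T$ is an operator on $A\otimes E$, put
\[
\|T\|_{\times}=\max|\langle u\otimes\varphi,T(v\otimes\psi)\rangle|,
\]
where the maximum is over unit vectors $u,v\in A$ and $\varphi,\psi\in E$. A unitary $T$ with $\|T\|_\times<1$ is called a universal entangler \cite{CDJYY}. The next result gives many universal entanglers for which this norm is a negative power of the dimension.

\begin{theorem}
\label{entangler}
Let $q>240$ be prime. There are explicit real orthogonal matrices $W_0,\ldots,W_{q-1}$, acting on a complex Hilbert space $A\otimes E$ with $\dim A=q^{481}$ and $\dim E\le 8q^{321}$, such that
\[
\|W_aW_b^*\|_\times\ll q^{-1/40}\qquad\text{whenever } a\ne b.
\]
\end{theorem}

Any real orthogonal $T$ satisfies $\|T\otimes T\|_\times=1$ with respect to the factors $A\otimes A$ and $E\otimes E$, because $T\otimes T$ fixes the maximally entangled vector. This is the source of the violation in Theorem \ref{channel}, and it also shows that Theorem \ref{entangler} cannot follow from a bound that is multiplicative under tensor products. We instead write a matrix coefficient of $W_aW_b^*$ as a sum over the edges of a bipartite graph on two copies of a set $X$, and separate the edges into heavy and light ones in the manner of Kahn and Szemer\'edi \cite{FKS}. The sparsity of the graph controls vectors that are concentrated on appreciably fewer than $|X|^{1/2}$ vertices. The remaining vectors are controlled by cancellation in sums of Weyl operators. Parseval's identity would give such cancellation only above $|X|^{1/2}$, and we make the two ranges overlap by the method of Bourgain's two-source extractor \cite{Bo}, in the form used by Lewko \cite{Le}.

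The numerical exponents have not been optimised. The violation in Theorem \ref{channel} is about $2\cdot10^{-5}$ times the number of input qubits. In particular our entropy is a small fixed multiple of the logarithm of the output dimension, whereas in \cite{HW} it is within $O_p(1)$ of that logarithm. We make no claim at $p=1$.

\section{Notation}

Inner products are conjugate-linear in the first variable, and $\|\cdot\|$ denotes the Euclidean or operator norm. The standard basis vectors of $\C^Y$ are written $\ket{y}$ for $y\in Y$. We put $e_n(x)=\exp(2\pi i x/n)$. The constants implied by $\ll$ are absolute.

\subsection{The moment curve}

Let $t=240$, and let $q>t$ be prime. Let $F$ be the field obtained by adjoining to $\F_q$ a square root of the least quadratic non-residue, and use the resulting basis to identify $F$ with $\F_q^2$. Let $X=F^t$, so that $|X|=q^{480}$, and define $\gamma:F\to X$ by
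\[
\gamma(c)=(c,c^2,\ldots,c^t).
\]

\subsection{The paraboloid}

Let $\ell$ be the least prime exceeding $q^{160}$, so that $\ell\le2q^{160}$. Let
\[
\cP=\{(w_1,w_2,w_3,w_1^2+w_2^2+w_3^2): w_i\in\F_\ell\}\subset\F_\ell^4 .
\]
We define an injection $h:X\to\cP$ by reading the $480$ coordinates of $x$ over $\F_q$ as the base $q$ digits of an integer less than $\ell^3$, and taking $w_1,w_2,w_3$ to be the base $\ell$ digits of that integer.

The additive energy $\cE(Y)$ of a set $Y\subset\F_\ell^4$ is the number of solutions to $y_1+y_2=y_3+y_4$ in $Y$. We shall need the following bound of Rudnev and Shkredov \cite[Lemma 4]{RS}, which rests on the point-plane incidence theorem of \cite{Ru}.

\begin{lemma}
\label{energy}
If $\ell$ is an odd prime and $Y\subset\cP$, then
\[
\cE(Y)\ll |Y|^3/\ell+|Y|^{5/2}+\ell^2|Y|.
\]
\end{lemma}

\subsection{Weyl operators}

Let $K$ be the space of complex functions on $\F_\ell^2$. For $\zeta=(y,z)\in\F_\ell^2\times\F_\ell^2$, let $U(\zeta)$ be the unitary operator on $K$ given by
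\[
(U(\zeta)\xi)(w)=e_\ell(z\cdot w)\,\xi(w-y).
\]
We have $U(\zeta)U(\zeta')=e_\ell([\zeta,\zeta'])U(\zeta')U(\zeta)$, where $[\zeta,\zeta']=z\cdot y'-z'\cdot y$ is a nondegenerate bilinear form on $\F_\ell^4$. For $x\in X$ we write $U_x=U(h(x))$. Then, for every integer $k$,
\begin{equation}
\label{commute}
U_x^kU_{x'}^k=e_\ell\big(k^2[h(x),h(x')]\big)U_{x'}^kU_x^k .
\end{equation}

\subsection{The unitaries and the channel}

Let $A=\C^X\otimes\C^{\F_q}$ and $E_0=\C^{\F_q}\otimes K$. The two middle factors of $A\otimes E_0$ have the orthonormal Bell basis
\[
\beta_c=q^{-1/2}\sum_{j\in\F_q}e_q(nj)\ket{j+m}\otimes\ket{j},\qquad c=(m,n)\in F.
\]
For each integer $0\le b<q$, we define a unitary operator $G_b$ on $A\otimes E_0$ by
\begin{equation}
\label{Wdef}
G_b\big(\ket{x}\otimes\beta_c\otimes\xi\big)=\ket{x+b\gamma(c)}\otimes\beta_c\otimes U_x^b\,\xi,\qquad x\in X,\ c\in F,\ \xi\in K.
\end{equation}
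To obtain real matrices, let $E=E_0\otimes\C^2$ and put
\begin{equation}
\label{real}
W_b=\operatorname{Re}G_b\otimes\begin{pmatrix}1&0\\0&1\end{pmatrix}+\operatorname{Im}G_b\otimes\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\end{equation}
where real and imaginary parts are taken entrywise in the standard basis. In an eigenbasis of the last $2\times2$ matrix we have $W_b=G_b\oplus\overline{G_b}$, so $W_b$ is real orthogonal. Note that $\dim A=q^{481}$ and $\dim E=2q\ell^2\le8q^{321}$. The channel of Theorem \ref{channel} maps operators on $A\otimes E$ to operators on $A$ by
\begin{equation}
\label{Phidef}
\Phi(\rho)=\frac1J\sum_{b=0}^{J-1}\tr_E\big(W_b\,\rho\, W_b^*\big).
\end{equation}

\section{Proof of Theorem \ref{channel}}
\label{sec3}

In this section we assume Theorem \ref{entangler}. Choose $0<\eta\le1$ with $\eta\ll q^{-1/40}$ such that $\|W_aW_b^*\|_\times\le\eta$ for all $a\neq b$.

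\begin{proof}
The middle inequality of (\ref{main}) is the lower bound in (\ref{range}). For the first inequality we use the maximally entangled input, as in \cite{HW}. Let $\Omega_A\in A\otimes A$ and $\Omega_E\in E\otimes E$ be the maximally entangled unit vectors associated with the standard bases, and regard $\Omega=\Omega_A\otimes\Omega_E$ as a vector in $(A\otimes E)^{\otimes2}$. As $W_b$ is real orthogonal, $W_b\otimes W_b$ fixes $\Omega$. If we expand $(\Phi\otimes\Phi)(\Omega\Omega^*)$ using (\ref{Phidef}), each of the $J$ diagonal terms equals $J^{-2}\Omega_A\Omega_A^*$, and the other terms are positive semidefinite. This output therefore has an eigenvalue of size at least $1/J$, and so $\nu_p(\Phi\otimes\Phi)\ge1/J$.

For the last inequality, let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of an output $\Phi(\rho)$, extended by zeros. Let $\sigma=(\sigma_i)$ be the non-increasing sequence whose $r$th partial sum is $\min(r\eta,1)$, and let $\tau=\sigma+(1/J,0,0,\ldots)$. By Lemma \ref{spectrum} below and the identity $\sum\lambda_i=1$, each partial sum of $\lambda$ is at most the corresponding partial sum of $\tau$. Weak majorisation of non-negative sequences implies the same inequality between their $p$-norms. Since $\|\sigma\|_1=1$ and $\|\sigma\|_\infty=\eta$, we obtain
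\[
\|\Phi(\rho)\|_p\le\|\tau\|_p\le\frac1J+\|\sigma\|_p\le\frac1J+\eta^{1/p'},
\]
which proves (\ref{main}).

If $p$ is fixed and $J=\lfloor q^{1/(50p')}\rfloor$, then (\ref{main}) shows that $\nu_p(\Phi)$ and $\nu_p(\Phi\otimes\Phi)$ are both $(1+o(1))q^{-1/(50p')}$. The statement about entropies follows on taking logarithms.
\end{proof}

\begin{lemma}
\label{spectrum}
For every density matrix $\rho$ and every $r\ge1$, the sum of the $r$ largest eigenvalues of $\Phi(\rho)$ is at most $1/J+r\eta$.
\end{lemma}

\begin{proof}
We may assume that $r\le\dim A$. Let $P$ be an orthogonal projection of rank $r$ on $A$, and consider the projections $Q_b=W_b^*(P\otimes I)W_b$. We shall use twice that the norm of a block matrix is at most the norm of the matrix formed by the norms of its blocks.

Suppose that $a\ne b$. In an orthonormal basis of the range of $P$, the operator $(P\otimes I)W_aW_b^*(P\otimes I)$ is an $r\times r$ matrix of operators on $E$, each of norm at most $\eta$. Hence $\|Q_aQ_b\|\le r\eta$.

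Next, let $R$ be the block row $(Q_0,\ldots,Q_{J-1})$. Then $RR^*=\sum_bQ_b$, while $R^*R$ has blocks $Q_aQ_b$. It follows that $\|\sum_bQ_b\|\le1+(J-1)r\eta$, and so
\[
\tr\big(P\,\Phi(\rho)\big)=\frac1J\tr\Big(\rho\sum_bQ_b\Big)\le\frac1J+r\eta.
\]
Maximising over $P$ gives the lemma.
\end{proof}

\subsection{A result on parallel repetition}

If $\Pi$ is an orthogonal projection on $A\otimes B$, then $\|\Pi\|_\times$ is the largest probability with which an unentangled state passes the test $\Pi$. Its behaviour under tensor products governs parallel repetition for proof systems with two unentangled provers; see \cite{HM}. The case $p=\infty$ of Theorem \ref{channel} gives an explicit test whose acceptance probability is exponentially small in the number of qubits, and is asymptotically unchanged when two copies of the test must both be passed.

\begin{prop}
For each prime $q>240$ there is an explicit projection $\Pi$ on a space $A\otimes B$ of dimension $q^{O(1)}$ such that $\|\Pi\|_\times$ and $\|\Pi\otimes\Pi\|_\times$ are both $(1+o(1))q^{-1/50}$. The second norm is taken with respect to the factors $A\otimes A$ and $B\otimes B$.
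\end{prop}

\begin{proof}
Let $J=\lfloor q^{1/50}\rfloor$ and $B=E\otimes\C^J$. Let $V$ be the isometry $\xi\mapsto J^{-1/2}\sum_{b<J}W_b\xi\otimes\ket{b}$, so that $\Phi(\rho)=\tr_B(V\rho V^*)$, and let $\Pi=VV^*$. Both $\|\Pi\|_\times$ and $\nu_\infty(\Phi)$ equal the maximum of $|\langle u\otimes w,V\xi\rangle|^2$ over unit vectors $u,w,\xi$. The same argument applied to $V\otimes V$ gives $\|\Pi\otimes\Pi\|_\times=\nu_\infty(\Phi\otimes\Phi)$, and we conclude by (\ref{main}).
\end{proof}

\section{Proof of Theorem \ref{entangler}}
\label{sec4}

Fix $a\ne b$ and put $k=a-b$, which is nonzero modulo both $q$ and $\ell$. After a change of basis in $E$ we have $E=E_0\oplus E_0$ and $W_aW_b^*=G_aG_b^*\oplus\overline{G_aG_b^*}$. Complex conjugation preserves product vectors, so the two summands have the same norm $\|\cdot\|_\times$. It therefore suffices to bound
\[
I=\langle u\otimes\varphi,\,G_aG_b^*(v\otimes\psi)\rangle
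\]
for unit vectors $u,v\in A$ and $\varphi,\psi\in E_0$.

Write $v=\sum_{y\in X}\ket{y}\otimes v_y$ with $v_y\in\C^{\F_q}$, and $\psi=\sum_{j\in\F_q}\ket{j}\otimes\psi_j$ with $\psi_j\in K$. Expanding in the Bell basis gives $v\otimes\psi=\sum_{y,c}\ket{y}\otimes\beta_c\otimes f_{y,c}$, where for $c=(m,n)$
\begin{equation}
\label{fdef}
f_{y,c}=q^{-1/2}\sum_{j\in\F_q}e_q(-nj)\,v_y(j+m)\,\psi_j .
\end{equation}
Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}
\label{flat}
\sum_{c\in F}\|f_{y,c}\|^2=\|v_y\|^2,\qquad \|f_{y,c}\|^2\le\|v_y\|^2/q.
\end{equation}
We define $u_z$, $\varphi_j$ and $g_{z,c}$ from $u\otimes\varphi$ in the same way. By (\ref{Wdef}),
\begin{equation}
\label{edges}
I=\sum_{x\in X}\sum_{c\in F}\big\langle g_{x+a\gamma(c),c},\,U_x^k f_{x+b\gamma(c),c}\big\rangle .
\end{equation}

Let $\Gamma$ be the bipartite graph on a left and a right copy of $X$ in which, for each $c\in F$, the left vertex $y$ is joined to the right vertex $y+k\gamma(c)$ by an edge with label $c$. Every vertex meets exactly one edge with each label. We identify the pair $(x,c)$ with the edge from $y=x+b\gamma(c)$ to $z=x+a\gamma(c)$, so that (\ref{edges}) is a sum over the edges of $\Gamma$. We give this edge the weight $\mu(x,c)=\|v_y\|\,\|u_z\|$. For each $c$, Cauchy--Schwarz gives
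\begin{equation}
\label{weight}
\sum_{x\in X}\mu(x,c)\le1.
\end{equation}
Let $L=q^{226}$. We call an edge heavy if its weight exceeds $1/L$, and light otherwise. Let $I=I_1+I_2$, where $I_1$ and $I_2$ are the contributions to (\ref{edges}) of the heavy and light edges respectively.

\begin{lemma}
\label{heavy}
The heavy edges satisfy $|I_1|\ll q^{-1/40}$.
\end{lemma}

\begin{proof}
By (\ref{weight}) there are at most $q^2L=q^{228}$ heavy edges. Lemma \ref{sparse} below allows us to assign each of them to one of its endpoints so that no vertex receives more than $d=2t\,q^{228/240}=2t\,q^{19/20}$ edges.

Consider the edges assigned to their left endpoints. By the second part of (\ref{flat}), the sum of $\|f_{y,c}\|^2$ over these edges is at most $\sum_y d\|v_y\|^2/q=d/q$. Distinct edges have distinct pairs $(z,c)$, so the sum of $\|g_{z,c}\|^2$ over them is at most $1$. By Cauchy--Schwarz, they contribute at most $(d/q)^{1/2}$ to $|I_1|$. The edges assigned to their right endpoints are treated by exchanging $f$ and $g$. Thus $|I_1|\le2(d/q)^{1/2}\ll q^{-1/40}$.
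\end{proof}

\begin{lemma}
\label{light}
The light edges satisfy $|I_2|\ll q^{-3/8}$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}
\label{spread}
\Big\|\sum_{x\in X}\alpha_xU_x^k\Big\|\ll q^{-19/8}\qquad\text{whenever}\quad\sum_x|\alpha_x|\le1\quad\text{and}\quad\max_x|\alpha_x|\le1/L.
\end{equation}
To see this, list $X$ in decreasing order of $|\alpha_x|$ and cut the list into consecutive blocks $S_1,S_2,\ldots$ of size $L$, the last of which may be shorter. Let $M_i$ be the maximum of $|\alpha_x|$ on $S_i$. Then $M_1\le1/L$ and $M_{i+1}\le L^{-1}\sum_{x\in S_i}|\alpha_x|$, so that $\sum_iM_i\le2/L$. Since $\ell^{4/3}\le L\le\ell^2$, we may apply Lemma \ref{weyl} below to each block. This bounds the norm in (\ref{spread}) by a constant times
\[
\ell^{1/4}L^{-3/16}\ll q^{40-339/8}=q^{-19/8},
\]
as claimed.

Now fix $c=(m,n)$. By (\ref{fdef}), the light edges with label $c$ contribute
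\[
\frac1q\sum_{i,j\in\F_q}e_q(n(i-j))\Big\langle\varphi_i,\ \sum_{x\in X}\alpha^{ij}_x\,U_x^k\psi_j\Big\rangle ,
\]
where
\[
\alpha_x^{ij}=\overline{u_{x+a\gamma(c)}(i+m)}\;v_{x+b\gamma(c)}(j+m)
\]
if $(x,c)$ is light, and $\alpha_x^{ij}=0$ otherwise. We have $|\alpha^{ij}_x|\le\min(\mu(x,c),1/L)$, so (\ref{weight}) shows that (\ref{spread}) applies for every $i$ and $j$. As $\sum_i\|\varphi_i\|$ and $\sum_j\|\psi_j\|$ are at most $q^{1/2}$, the contribution of the label $c$ is $\ll q^{-19/8}$. Summing over the $q^2$ labels gives the lemma.
\end{proof}

Lemmas \ref{heavy} and \ref{light} give $|I|\ll q^{-1/40}$, which is Theorem \ref{entangler}. It remains to prove the two lemmas that they used. The first relies on the fact that short sums of points of the moment curve are distinct, which is familiar from the work of Bose and Chowla \cite{BC} and of Wenger \cite{We}.

\begin{lemma}
\label{sparse}
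Given a set of at most $N$ edges of $\Gamma$, one may assign each edge to one of its endpoints so that no vertex receives more than $2tN^{1/t}$ edges.
\end{lemma}

\begin{proof}
We show that any nonempty subgraph of $\Gamma$ with at most $N$ edges and no isolated vertices has minimum degree $d\le2tN^{1/t}$. The lemma then follows by repeatedly choosing a vertex of least positive degree, assigning to it all the remaining edges that meet it, and deleting those edges.

We may assume that $d>t$. Fix a left vertex $y$ of the subgraph, and consider the walks of length $t$ in the subgraph that start at $y$ and have distinct labels $c_1,\ldots,c_t$. There are at least $(d-t)^t$ of these, and each is determined by its sequence of labels. Such a walk ends at the left vertex
\[
y+k\big(\gamma(c_1)-\gamma(c_2)+\cdots-\gamma(c_t)\big).
\]
If a second walk with labels $c_1',\ldots,c_t'$ has the same endpoint, then
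\[
\sum_{i\text{ odd}}\gamma(c_i)+\sum_{i\text{ even}}\gamma(c_i')=\sum_{i\text{ odd}}\gamma(c_i')+\sum_{i\text{ even}}\gamma(c_i).
\]
The labels on the two sides form multisets of size $t$ with the same first $t$ power sums. As $q>t$, Newton's identities show that these multisets are equal. The $c_i$ are distinct, so each of them must occur among $c'_1,\ldots,c'_t$, and the second sequence is a permutation of the first.

Hence at most $t!$ of our walks share an endpoint. The subgraph has at most $N$ left vertices, so $(d-t)^t\le t!\,N$, and $d\le t+tN^{1/t}\le2tN^{1/t}$.
\end{proof}

The final lemma bounds a sum of Weyl operators in terms of their commutation relations, a strategy used for Pauli and Majorana operators in \cite{HO}. After this reduction, the proof is the argument of \cite{Bo, Le} applied to vector-valued functions.

\begin{lemma}
\label{weyl}
Suppose that $\ell\nmid k$ and $\ell^{4/3}\le L\le\ell^2$. If $S\subset X$ has $|S|\le L$, and $|\alpha_x|\le1$ for $x\in S$, then
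\[
\Big\|\sum_{x\in S}\alpha_xU_x^k\Big\|\ll\ell^{1/4}L^{13/16}.
\]
\end{lemma}

\begin{proof}
Write $V_x=U_x^k$ and $\omega(x,y)=e_\ell(k^2[h(x),h(y)])$, and let $T=\sum_{x\in S}\alpha_xV_x$. Equation (\ref{commute}) gives $V_x^*V_y=\overline{\omega(x,y)}\,V_yV_x^*$. Let $\xi\in K$ be a unit vector, and put $\xi_x=\overline{\alpha_x}V_x^*\xi$, so that $\|\xi_x\|\le1$. Then
\[
\|T\xi\|^2=\sum_{x,y\in S}\overline{\alpha_x}\alpha_y\langle\xi,V_x^*V_y\xi\rangle=\sum_{x\in S}\Big\langle\sum_{y\in S}\omega(x,y)\xi_y,\ \xi_x\Big\rangle .
\]
Applying Cauchy--Schwarz in $x$ and expanding the square, we obtain
\[
\|T\xi\|^4\le|S|\sum_{x\in S}\Big\|\sum_{y\in S}\omega(x,y)\xi_y\Big\|^2\le|S|\sum_{y,y'\in S}\Big|\sum_{x\in S}\omega(x,y)\overline{\omega(x,y')}\Big|.
\]
For $\zeta\in\F_\ell^4$, let $r(\zeta)$ be the number of pairs $y,y'\in S$ with $h(y)-h(y')=\zeta$, and let
\[
s(\zeta)=\sum_{x\in S}e_\ell\big(k^2[h(x),\zeta]\big).
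\]
The last inequality says that $\|T\|^4\le|S|\sum_\zeta r(\zeta)|s(\zeta)|$. Let $\cE=\cE(h(S))$. Because $h$ is injective and the form $k^2[\cdot,\cdot]$ is nondegenerate, we have
\[
\sum_\zeta r(\zeta)=|S|^2,\qquad\sum_\zeta r(\zeta)^2=\cE,\qquad\sum_\zeta|s(\zeta)|^4=\ell^4\cE .
\]
H\"older's inequality now gives
\[
\|T\|^4\le|S|\Big(\sum_\zeta r(\zeta)\Big)^{1/2}\Big(\sum_\zeta r(\zeta)^2\Big)^{1/4}\Big(\sum_\zeta|s(\zeta)|^4\Big)^{1/4}=\ell\,|S|^2\cE^{1/2}.
\]
As $h(S)\subset\cP$ and $\ell^{4/3}\le L\le\ell^2$, Lemma \ref{energy} gives $\cE\ll L^{5/2}$. Hence $\|T\|^4\ll\ell L^{13/4}$, as required.
\end{proof}

\end{document}
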